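\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title{Components of moduli of principal bundles\\
over surfaces with $K\cdot H<0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
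\maketitle

\begin{abstract}
Let $G$ be a simple and simply connected complex group, and $(X,H)$ a
polarized surface with $K_X\cdot H<0$. We determine the components of the
moduli stack of semistable principal $G$-bundles over $X$, for every value
of $c_2$.

The stack is irreducible, with one exception. When $X$ is rational, $G=E_8$,
$c_2=4$ and $\Pic(X)$ contains an $E_8$ lattice orthogonal to $K_X$ and $H$,
there are two components. The second one consists of a single bundle, the
tautological bundle of this lattice.
\end{abstract}

\section{Introduction}

Given a smooth complex projective surface $X$, an ample divisor $H$ and a
simple, simply connected group $G$, we write $\cM_H(k)$ for the stack of
$H$-semistable principal $G$-bundles over $X$ with $c_2=k$. If the canonical
class satisfies $K\cdot H<0$, then every such bundle $P$ has
\[
H^2(X,\ad P)=H^0(X,\ad P\otimes K)^{\vee}=0,
\]
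so $\cM_H(k)$ is smooth. We ask how many components it has. Irreducibility
is one of the basic questions on moduli of principal bundles over surfaces
left open by Balaji \cite{Ba}.

For vector bundles the answer is well understood. Irreducibility over $\PP^2$
is classical \cite{Hu,DLP,HiL}. Walter \cite{W} proved it over birationally
ruled surfaces when $(K+F)\cdot H<0$, where $F$ is a fiber. For slope stable
bundles the hypothesis $K\cdot H<0$ suffices, by the method of Beauville and
Markman \cite{Be,Ma}; see Yoshioka's recent note \cite{Y}. That method writes
the diagonal of a smooth projective moduli space of sheaves as a Chern class
of an Ext complex, and it is not available for other structure groups.

For other groups much less was known. Ottaviani \cite{O} treated stable
symplectic bundles over $\PP^2$ and asked about orthogonal ones. Abuaf and
Boralevi \cite{AB} obtained a partial answer when the rank is $c_2$ or
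$c_2-1$. For bundles over the plane with a trivialization along a line,
general groups are treated in \cite{BFG}.

For $G=E_8$ there is also a very special bundle. A sublattice
$\Lambda\subset K^{\perp}\subset\Pic(X)$ isomorphic to the negative definite
$E_8$ lattice defines an $E_8$-bundle $P_\Lambda$ with
\[
\ad P_\Lambda=O^{\oplus 8}\oplus
\bigoplus_{\alpha\in\Lambda,\ \alpha^2=-2}O(\alpha).
\]
Over a del Pezzo surface of degree one this is the tautological bundle of
Friedman--Morgan \cite{FM} and Leung \cite{L}, and it is rigid \cite{FM,CL}.
We show that these bundles are the only obstruction to irreducibility.

\begin{theorem}[Propositions \ref{irrational}, \ref{classical} and Theorem
\ref{exceptional}]\label{main}
Suppose $K\cdot H<0$ and $k\geq0$. Then $\cM_H(k)$ is nonempty and
irreducible, except when all of the following hold:
\begin{enumerate}
\item[(i)] $X$ is rational, $G=E_8$ and $k=4$;
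\item[(ii)] $\{K,H\}^{\perp}\subset\Pic(X)$ contains an $E_8$ lattice
$\Lambda$.
\end{enumerate}
In that case $\Lambda$ is unique and $\cM_H(4)$ has exactly two connected
components. One of them consists of the single bundle $P_\Lambda$.
\end{theorem}

In particular, semistable $E_8$-bundles with $c_2=4$ over an anticanonically
polarized del Pezzo surface of degree one form a disconnected stack. For
stable bundles there is no exception.

\begin{theorem}[\S\ref{proofs}]\label{stable}
Suppose $K\cdot H<0$. The stack of $H$-stable $G$-bundles with $c_2=k$ is
empty or irreducible. Whether it is empty, and its birational type if it is
not, are the same for all such $H$.
\end{theorem}

The main difficulty lies with rational surfaces on which no ruling satisfies
Walter's inequality. Examples are del Pezzo surfaces of degree at most two
with $H=-K$, and rational elliptic surfaces with $H$ close to the elliptic
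fiber. We attach to each component the convex cone of polarizations for which
it has a semistable member. On a wall of this cone, the general bundle has a
parabolic reduction without singular points whose normal bundle has no
cohomology. For classical groups this contradicts Riemann--Roch. For
exceptional groups it allows us to deform $X$ to a very general surface.
There, after contracting curves on which the bundle is trivial, an extremal
ray of the cone forces $X$ to be a del Pezzo surface of degree one.

Section 2 constructs one component for each $k$ and settles the case of
irrational surfaces. Section 3 studies walls and deals with the classical
groups. Section 4 deals with the exceptional groups and completes the proofs.
The appendix collects the facts we use on bundles over $\PP^1$ and on
semistability.

Notations: $\fg$ is the Lie algebra of $G$, $\theta$ its highest root and
$h^\vee$ its dual Coxeter number. We put $c_2(P)=c_2(\ad P)/2h^\vee$, which
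is an integer, and we identify $\ad P$ with its dual by the Killing form.
Semistability always means slope semistability, and $P$ is semistable when
$\ad P$ is. We always assume that $X$ has an ample class with $K\cdot H<0$.
Thus either $X=\PP^2$, or $X$ has a \emph{ruling} $\pi:X\to B$, that is, a
morphism to a smooth curve with general fiber $F\cong\PP^1$. When $X=\PP^2$,
$F$ denotes a general line.

\section{The main component}

\subsection{Unobstructed bundles}

\begin{definition}
$\cU(X)$ is the open substack of $\Bun_G(X)$ on which $H^2(X,\ad P)=0$. A
\emph{component} means a connected component of $\cU(X)$.
\end{definition}

The stack $\cU(X)$ is smooth, so components are irreducible. When
$K\cdot H<0$, the stack $\cM_H(k)$ is open in $\cU(X)$. Our task is to list
the components which meet it.

We will deform bundles until they are trivial on a rational curve, and then
contract the curve. For $(-2)$-curves this technique appears in
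\cite[\S3]{FM} and \cite{CL}.

\begin{lemma}\label{restrict}
Let $Z$ be a component and $C\subset X$ a smooth rational curve. If some
$P\in Z$ has $H^0(\ad P(K+C))=0$, then the general member of $Z$ is trivial
on $C$.
\end{lemma}

\begin{proof}
By Serre duality $H^2(\ad P(-C))=0$, so $H^1(X,\ad P)\to H^1(C,\ad P)$ is
surjective. Hence the restriction morphism $Z\to\Bun_G(C)$ is smooth at $P$.
The trivial bundle is open and dense in the target by Lemma \ref{line}.
\end{proof}

\begin{lemma}\label{descend}
Let $f:X\to Y$ contract a $(-1)$-curve $E$. Then $f^*$ identifies $\cU(Y)$
with the open substack of $\cU(X)$ of bundles which are trivial on $E$.
\end{lemma}

\begin{proof}
Since $G$ is affine and $Rf_*O_X=O_Y$, pullback is fully faithful and
preserves the cohomology of adjoint bundles. So it is an open immersion.
Suppose $P$ is trivial on $E$. As $H^1(E,O(-jE))=0$ for $j\geq0$, it is
trivial on the formal neighborhood of $E$. Choose $G\subset GL_n$. By the
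theorem on formal functions, the associated vector bundle is a pullback from
$Y$. Its reduction to $G$ over $Y\setminus f(E)$ extends to $Y$, because
$GL_n/G$ is affine.
\end{proof}

Let $R\subset X$ be a set of $k\geq0$ points. As $H^2(O_X)=0$, Serre's
construction gives a locally free extension $0\to O\to V\to I_R\to0$. Let
$P_R$ be the $G$-bundle induced from $V$ by the homomorphism $SL_2\to G$
attached to $\theta$. Then $c_2(P_R)=k$, and $P_R$ is trivial on every smooth
rational curve disjoint from $R$. Away from $R$, the bundle $\ad P_R$ is a
successive extension of trivial line bundles. Therefore
\begin{equation}\label{antieff}
-c_1(\mathcal{F})\text{ is effective or zero for every subsheaf }
\mathcal{F}\subset\ad P_R .
\end{equation}
In particular $P_R$ is semistable for every polarization.

\subsection{Bundles which are trivial on a general fiber}

The next proposition is an analogue of Walter's theorem on prioritary sheaves
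\cite{W}. As in \cite{BFG}, we describe a bundle through its jumping fibers.

\begin{proposition}\label{fiber}
The $G$-bundles with $c_2=k$ which are trivial on a general $F$ form an
irreducible open substack $\cT_k$ of $\cU(X)$.
\end{proposition}

\begin{proof}
Suppose first that we have a ruling $\pi:X\to B$. If $P$ is trivial on a
general fiber and $L$ is a line bundle with $L\cdot F=0$, then
$R^1\pi_*(\ad P\otimes L)$ is a torsion sheaf. Hence
\begin{equation}\label{h2}
H^2(X,\ad P\otimes L)=0 .
\end{equation}
So $\cT_k$ is open in $\cU(X)$, and it suffices to prove that it is
connected. By \eqref{h2} and Lemmas \ref{restrict} and \ref{descend}, we may
contract $(-1)$-curves in the fibers and assume that $\pi$ is a
$\PP^1$-bundle.

Let $S\to\cT_k$ be a smooth morphism from a connected variety. By \eqref{h2},
the Kodaira--Spencer map
\begin{equation}\label{ks}
T_sS\longrightarrow\bigoplus_i H^1(F_{b_i},\ad P_s)
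\end{equation}
is surjective for any distinct points $b_1,\dots,b_j\in B$. In particular,
locally over $B$, the map $S\times B\to\Bun_G(\PP^1)$ is smooth. Let
$J\subset S\times B$ be the locus where $P_s|_{F_b}$ is nontrivial. It is
finite over $S$. By Lemma \ref{line}, outside a subset of codimension two in
$S\times B$, it is a smooth divisor on which the splitting type is
$\theta^\vee$. After shrinking $S$, this holds on all of $J$, and $J\to S$ is
\'etale by generic smoothness. Then $\{s\}\times B$ is transverse to $J$. So
over the formal disc at each jumping point, $P_s$ is isomorphic to the bundle
$\mathcal{P}_0$ of Lemma \ref{line}(iii). We say that such a bundle has
\emph{simple jumps}.

The number $j$ of simple jumps is determined by $k$. Indeed, if $D\cdot F=-1$,
then $\pi_*(\ad P(D))=0$, and $R^1\pi_*(\ad P(D))$ has length $2h^\vee k$ by
Riemann--Roch. Every simple jump contributes the same positive amount to this
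length. Moreover the jumping points move independently, by \eqref{ks}, so the
map $S\to\operatorname{Sym}^jB$ is dominant. It follows that any two connected
components of $\cT_k$ contain bundles with simple jumps over one and the same
set $I\subset B$. We will connect any two such bundles inside $\cT_k$.

If $I$ is empty, they are pullbacks from $B$, and $\Bun_G(B)$ is connected
because $G$ is simply connected. Otherwise they are pullbacks over the affine
curve $B\setminus I$, and hence trivial there; see \cite{DS} for both facts.
Fix a trivialization of $\mathcal{P}_0$ over $\PP^1_{\CC((t))}$. Each of our
bundles is obtained from the trivial bundle and copies of $\mathcal{P}_0$ by
Beauville--Laszlo gluing \cite{BL}, using elements $g_b\in G(\CC((t)))$ for
$b\in I$. Since $G$ is simply connected, each $g_b$ is a product
$\prod x_{\alpha_i}(u_i)$ of elements of root subgroups. Gluing by
$\prod x_{\alpha_i}(zu_i)$, with $z\in\mathbb{A}^1$, connects the bundle to
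the one with all $g_b=1$.

Finally let $X=\PP^2$. Any two bundles in $\cT_k$ are trivial on a common
line. Blow up a point of this line, and apply the previous case and Lemma
\ref{descend}.
\end{proof}

\begin{definition}
The component $Z_k$ containing $\cT_k$ is called the \emph{main component}
with $c_2=k$.
\end{definition}

It contains all the bundles $P_R$ with $|R|=k$. So it does not depend on the
ruling, and it meets $\cM_H(k)$ for every $H$. In the setting of Lemma
\ref{descend}, $f^*$ takes main components into main components. Lemma
\ref{restrict} gives the following criterion.

\begin{lemma}\label{walter}
A component which has an $H$-semistable member, for some ample $H$ with
$(K+F)\cdot H<0$, is a main component.
\end{lemma}

\subsection{Irrational surfaces}

\begin{proposition}\label{irrational}
If $X$ is not rational and $K\cdot H<0$, then $\cM_H(k)\subset Z_k$.
\end{proposition}

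\begin{proof}
Here $B$ has genus $g\geq1$. Let $S\to\cM_H(k)$ be a smooth morphism from a
connected variety. The splitting type of $P_s|_{F_b}$ is constant on a dense
open subset of $S\times B$. Take $P=P_s$ with $s$ in the projection of this
subset. For general $b$, deformations of $P$ do not change its splitting type
on $F_b$, so the map $H^1(X,\ad P)\to H^1(F_b,\ad P)$ is zero.

Let $W$ be the quotient of $R^1\pi_*\ad P$ by its torsion. The map
$H^1(X,\ad P)\to H^0(B,W)$ is surjective, and its image vanishes at a general
point. Hence $H^0(B,W)=0$. By relative duality,
\[
W':=\pi_*(\ad P\otimes K)\cong W^\vee\otimes K_B ,
\]
so $H^1(B,W')=0$. Every quotient bundle of $W'$ therefore has slope at least
$g-1\geq0$, which means that $W'$ is nef. If $W'\neq0$, then the image of
$\pi^*W'\to\ad P\otimes K$ is a nonzero subsheaf of nonnegative $H$-degree.
This is impossible, as $\ad P\otimes K$ is semistable of negative slope. Thus
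$H^1(F_b,\ad P)=0$ for general $b$, and $P\in\cT_k$ by Lemma \ref{line}.
\end{proof}

\section{Variation of the polarization}

For a $G$-bundle $P$, let $\Sigma(P)$ be the set of classes
$c_1(\mathcal{F})\in NS(X)$ of subsheaves $\mathcal{F}\subset\ad P$. For a
component $Z$, put $\Sigma(Z)=\bigcap_{P\in Z}\Sigma(P)$. Having a subsheaf
with a given Chern character is a closed condition, by properness of Quot
schemes. Hence $\Sigma(P)=\Sigma(Z)$ for very general $P\in Z$.

From here until \S\ref{proofs} we assume that $X$ is rational.

\subsection{The semistable cone of a component}

Let $\Omega\subset\Pic(X)\otimes\mathbb{R}$ be the open convex cone of ample
classes $H$ with $K\cdot H<0$.

\begin{definition}
The \emph{semistable cone} of a component $Z$ is
\[
A(Z)=\{H\in\Omega\mid \xi\cdot H\leq0\text{ for all }\xi\in\Sigma(Z)\}.
\]
We call $Z$ an \emph{extra component} if $A(Z)\neq\emptyset$ and $Z$ is not a
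main component.
\end{definition}

The set $A(Z)$ is convex and closed in $\Omega$. A class $H\in\Omega$ lies in
it exactly when $Z$ has an $H$-semistable member, and then the very general
member is $H$-semistable.

\begin{lemma}\label{cone}
(i) $Z$ is a main component if and only if $A(Z)=\Omega$.

(ii) For $H_0\in A(Z)$, the set
$\Sigma_0=\{\xi\in\Sigma(Z)\mid\xi\cdot H_0=0\}$ is finite. There is a
neighborhood of $H_0$ on which all other elements of $\Sigma(Z)$ are negative.
\end{lemma}

\begin{proof}
(i) One direction is \eqref{antieff}. For the other, take $H\in\Omega$ and
$t\gg0$. Since $(K+F)\cdot F=-2$, the class $H+tF\in\Omega$ satisfies the
inequality of Lemma \ref{walter}.

(ii) Take $P\in Z$ and an embedding $\ad P\subset O(D)^{\oplus n}$. If $\xi$
is the class of a subsheaf of rank $r$, then $rD-\xi$ is effective or zero.
Let $H$ range over a bounded neighborhood of $H_0$ on which $2H-H_0$ is ample.
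If $\xi\cdot H\geq0$, then $(rD-\xi)\cdot H_0\leq2rD\cdot H$. There are only
finitely many effective classes of bounded degree, so only finitely many
$\xi$ occur. Now shrink the neighborhood.
\end{proof}

Thus $A(Z)$ is locally a rational polyhedral cone, and its rational points
are dense in it and in its boundary in $\Omega$. If $Z$ is extra, this
boundary is nonempty. So we can choose rational classes $H_0\in A(Z)$ and
$H_1\in\Omega\setminus A(Z)$ such that
\begin{equation}\label{near}
\xi\in\Sigma(Z),\quad\xi\cdot H_1\geq0\quad\Longrightarrow\quad
\xi\cdot H_0=0 .
\end{equation}

If $\mathcal{F}$ is an $H_0$-semistable torsion free sheaf of degree zero,
then
\begin{equation}\label{van}
H^2(\mathcal{F})=0\quad\text{and}\quad
\chi(\mathcal{F})\leq h^0(\mathcal{F})\leq\rk\mathcal{F}.
\end{equation}
This follows from Serre duality and the injectivity of
$H^0(\mathcal{F})\otimes O\to\mathcal{F}$. If $\mathcal{F}$ is locally free
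and $h^0(\mathcal{F})=\rk\mathcal{F}$, then $\mathcal{F}$ is trivial.

\subsection{The general bundle on a wall}

Let $Z$ be an extra component, with $H_0$ and $H_1$ as in \eqref{near}. For
$P\in Z$, let $\fq\subset\ad P$ be the part with slopes $\geq0$ of the
Harder--Narasimhan filtration with respect to $H_1$. Put $N=\ad P/\fq$. Away
from a finite set, $\fq$ comes from a reduction of $P$ to a proper parabolic
subgroup $Q$ (Appendix). We have $c_1(\fq)\cdot H_1>0$ and
$H^0(N^{\vee\vee})=0$.

\begin{proposition}\label{wall}
For general $P\in Z$, this reduction is defined over all of $X$, and
$H^i(X,N)=0$ for every $i$.
\end{proposition}

For sheaves, the corresponding orthogonality of the factors of a generic
Harder--Narasimhan filtration goes back to \cite{DLP}. Here we must also rule
out singular points of the reduction.

\begin{proof}
Let $S\to Z$ be a smooth morphism from a connected variety. After shrinking
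$S$, all members are $H_0$-semistable, and the sheaves $\fq_s$ form a family
with flat quotients \cite[Theorem 2.3.2]{HL}. As $H^1(O_X)=0$, we may also
assume that the determinant of this family is a pullback from $X$. Fix
$P=P_s$, and let $X^\circ\subset X$ be the complement of the finite set where
$N$ is not locally free.

The sheaf $\fq$ is reflexive, hence locally free. Define $\delta:\fq\to O$ by
$\delta(y)=\operatorname{tr}(\ad y|_{\fq})$. This is the differential of the
character of $Q$ which defines $\det\fq$, and it is surjective over
$X^\circ$. Put
\[
\fq'=\ker\delta,\qquad N'=(\ad P/\fq')^{\vee\vee}.
\]

\emph{Step 1: $H^1(X,N')=0$.} Every first order deformation of $P$ comes from
$T_sS$. Over $X^\circ$ it therefore comes from a deformation of the
$Q$-bundle which keeps $\det\fq$ constant, that is, from a class in
$H^1(X^\circ,\fq')$. So the composition
\[
H^1(X,\ad P)\to H^1(X,\ad P/\fq')\to H^1(X,N')\to H^1(X^\circ,N')
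\]
is zero. The class $c_1(\fq')=c_1(\fq)$ is constant on $S$, so it lies in
$\Sigma(Z)$. By \eqref{near} it has $H_0$-degree zero. Hence $\fq'$ is
$H_0$-semistable and $H^2(\fq')=0$, so the first arrow is surjective. The
second is surjective because $\ad P/\fq'$ is torsion free, of finite colength
in $N'$. The third is injective because $N'$ is locally free. This proves
Step 1.

\emph{Step 2.} The exact sequence $0\to O\to N'\to N\to0$ over $X^\circ$
extends to an exact sequence
\[
0\to O\to N'\to N^{\vee\vee}\to\tau\to0
\]
over $X$, with $\tau$ of finite length. Step 1 and $H^2(O)=0$ give
$H^1(N'/O)=0$. Since $H^0(N^{\vee\vee})=0$, we get $H^0(\tau)=0$. Hence
$\tau=0$ and $H^1(N^{\vee\vee})=0$.

\emph{Step 3: $X^\circ=X$.} By Step 2, $O$ is a subbundle of $N'$, so the
dual map $N'^{\vee}\to O$ is surjective. The Killing form identifies
$N'^\vee$ with $(\fq')^\perp\subset\ad P$. Near a given point $x\in X$, choose
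a section $h$ of $(\fq')^\perp$ which maps to $1$.

At a point of $X^\circ$, in a frame of the $Q$-bundle, $h$ lies in
$h_\delta+\fu$. Here $\fu$ is the nilradical of $\operatorname{Lie}Q$, and
$h_\delta$ is the element of a Cartan subalgebra dual to the sum of the roots
of $\fu$. The element $h_\delta$ centralizes the Levi subalgebra and has
positive eigenvalues on $\fu$. So all of $h_\delta+\fu$ is conjugate to
$h_\delta$ under $Q$, and $\fq$ is the sum of the eigenspaces of $\ad h$ with
eigenvalues $\geq0$. Semisimple adjoint orbits are closed, so $h(x)$ is also
conjugate to $h_\delta$. The same sum of eigenspaces is then a bundle of
parabolic subalgebras near $x$. It equals $\fq$, since both sheaves are
saturated.

Thus $N=N^{\vee\vee}$ and $H^0(N)=H^1(N)=0$. Finally $H^2(N)$ is a quotient
of $H^2(\ad P)=0$.
\end{proof}

\subsection{The classical groups}

\begin{proposition}\label{classical}
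If $G$ is $SL_n$, $Sp_n$ or $Spin_n$ $(n\geq7$ in the last case$)$, then
there is no extra component.
\end{proposition}

\begin{proof}
Suppose $Z$ is extra. Take $H_0,H_1$ as in \eqref{near} and a very general
$P\in Z$. Let $V$ be the bundle of rank $n$ associated with the standard
representation. It is $H_0$-semistable and $H_1$-unstable. Let $V_1\subset V$
be the maximal destabilizing subsheaf for $H_1$, and put $r=\rk V_1$ and
$\xi=c_1(V_1)$. Then $\xi\cdot H_1>0$.

Comparing slopes shows that the map $\fq\otimes V_1\to V/V_1$ vanishes. The
standard representation has only finitely many $Q$-invariant subspaces, so
$V_1$ is associated with one of them. By Proposition \ref{wall} it is a
subbundle. In the symplectic and orthogonal cases it is isotropic, because
$V_1\otimes V_1$ is $H_1$-semistable of positive slope.

Put $V_2=V/V_1$ for $SL_n$, and $V_2=V_1^\perp/V_1$ otherwise. Let
$m=\rk V_2$. Let $\fq_1\supset\fq$ be the stabilizer of $V_1$ in $\ad P$, and
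put $N_1=\ad P/\fq_1$. In $K$-theory,
\[
N_1=V_1^\vee\otimes V_2,\qquad
V_1^\vee\otimes V_2+S^2V_1^\vee,\qquad
V_1^\vee\otimes V_2+\textstyle\bigwedge^2V_1^\vee
\]
in the three cases. In each case $c_1(\fq_1)$ is a positive multiple of
$\xi$, so $\xi\cdot H_0=0$ by \eqref{near}. Therefore $\fq_1$, $V_1$ and
$V_2$ are $H_0$-semistable of degree zero.

We have $H^0(\fq_1/\fq)\subset H^0(N)=0$. Also $H^2(\fq_1/\fq)=0$, by
\eqref{van} applied to $\fq_1$. As $\chi(N)=0$, this gives
\begin{equation}\label{nonneg}
\chi(N_1)=-\chi(\fq_1/\fq)\geq0 .
\end{equation}
On the other hand, $V_1^\vee$ and $O(\pm\xi)$ have no sections. So
\eqref{van} gives
\[
a:=\chi(V_1^\vee)\leq0,\qquad b_\pm:=\chi(O(\pm\xi))\leq0,\qquad
c:=\chi(V_2)-m\leq0 .
\]
We now compute $\chi(N_1)$ from the Riemann--Roch formula
$\chi=\rk-\frac12c_1\cdot K+\operatorname{ch}_2$.

(a) For $SL_n$ we get $\chi(N_1)=ma+rc+\xi^2$. This is negative by the Hodge
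index theorem, which contradicts \eqref{nonneg}.

(b) For $Sp_n$ we get
\[
\chi(N_1)=(m+r+2)a+rc+b_+-\tfrac12(r+1)(r+2)<0,
\]
which again contradicts \eqref{nonneg}.

(c) For $Spin_n$ we get
\[
\chi(N_1)=(m+r-2)a+rc+b_--\tfrac12(r-1)(r-2).
\]
Every term is nonpositive, so \eqref{nonneg} forces $c=b_-=0$. Since $c=0$,
the vector bundle $V_2$ is trivial, and its quadratic form is constant.
Topologically $V$ is the orthogonal sum of $V_2$ and $V_1\oplus V_1^\vee$, so
$w_2(V)\equiv\xi$ modulo $2$. As $V$ is a spin bundle, $\xi=2\eta$ for some
$\eta\in\Pic(X)$. This class is nonzero and has $H_0$-degree zero, so
$\chi(O(\pm\eta))\leq0$. Then
\[
b_-=3\chi(O(-\eta))+\chi(O(\eta))-3<0,
\]
a contradiction.
\end{proof}

\section{Exceptional groups and the tautological $E_8$-bundle}

Until \S\ref{proofs}, $G$ is of exceptional type, so its rank is at most
eight.

\subsection{The bundle $P_\Lambda$}

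Let $\Lambda\subset K^\perp$ be a negative definite $E_8$ lattice, and $T$ a
maximal torus of $E_8$. An isomorphism $X^*(T)\to\Lambda\subset\Pic(X)$ which
takes roots to roots defines a $T$-bundle. We write $P_\Lambda$ for the
induced $E_8$-bundle. It does not depend on the isomorphism, since any two
differ by an element of the Weyl group. From $c_2(\ad P_\Lambda)=240$ and
$h^\vee=30$ we get $c_2(P_\Lambda)=4$.

Suppose that some $H\in\Omega$ is orthogonal to $\Lambda$. For a root
$\alpha\in\Lambda$ we have $H^0(O(\alpha))=H^2(O(\alpha))=0$ by degrees, and
$\chi(O(\alpha))=0$. Hence $H^1(\ad P_\Lambda)=H^2(\ad P_\Lambda)=0$; compare
\cite{FM,CL}. So $P_\Lambda$ is an open dense point of a component
$Z_\Lambda$, and
\[
A(Z_\Lambda)=\Omega\cap\Lambda^\perp .
\]
By Lemma \ref{cone}(i), $Z_\Lambda$ is an extra component. The main result of
this section is the converse.

\begin{theorem}\label{exceptional}
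If $Z$ is an extra component, then $G=E_8$ and $Z=Z_\Lambda$ for some
$\Lambda$.
\end{theorem}

We prove this for unnodal surfaces in \S\ref{unnodalsec}, and in general in
\S\ref{generalsec}. The following lemma lets us recognize $P_\Lambda$.

\begin{lemma}\label{recognize}
Let $H\in\Omega$ be rational and $\Lambda\subset\{K,H\}^\perp$ an $E_8$
lattice. Suppose that $P$ is an $H$-semistable $G$-bundle, and that
$\Hom(O(\alpha),\ad P)\neq0$ for every root $\alpha\in\Lambda$. Then $G=E_8$
and $P\cong P_\Lambda$. In particular, $P_\Lambda$ is the only $H$-semistable
member of $Z_\Lambda$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\Aut(\fg)$ be the group of Lemma \ref{tannaka}. The line
bundles $O(\alpha)$ give $240$ eigenlines of $\Gamma$ in $\fg$, with distinct
nontrivial characters. Hence $G=E_8=\Aut(\fg)$.

Let $T$ be a maximal torus of $\Gamma$. The kernel of
$X^*(\Gamma)\to X^*(T)$ is finite, and so it is zero, as $\Pic(X)$ is torsion
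free. Thus $T$ has rank eight, and the eigenlines are its root spaces. Since
$\Gamma$ preserves every root space, $\Gamma=T$. It follows that
$\ad P=O^{\oplus8}\oplus\bigoplus O(\alpha)$, and that $H^0(\ad P)$ spans a
Cartan subalgebra of the generic fiber.

Invariant polynomials are constant on any section of $\ad P$. So a general
section lies in one regular semisimple orbit at all points of $X$, and it
reduces $P$ to $T$. The resulting homomorphism $X^*(T)\to\Pic(X)$ takes the
roots bijectively to those of $\Lambda$. Hence $P\cong P_\Lambda$. The last
assertion follows by semicontinuity.
\end{proof}

\subsection{Proof for unnodal surfaces}\label{unnodalsec}

We call $X$ \emph{unnodal} if it contains no smooth rational curve of
self-intersection at most $-2$. A blowdown of an unnodal surface is unnodal.

\begin{proposition}\label{unnodal}
Let $X$ be unnodal and $Z$ an extra component. Then $G=E_8$, and there is a
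birational morphism $f:X\to Y$ to a del Pezzo surface of degree one such that
$Z=Z_\Lambda$ with $\Lambda=f^*(K_Y^\perp)$.
\end{proposition}

\begin{proof}
We use induction on the Picard number $\rho$. If $\rho\leq2$, then $-K-F$ is
effective and nonzero, so there is no extra component by Lemma \ref{walter}.
Let $\rho\geq3$.

Suppose first that the general member of $Z$ is trivial on some $(-1)$-curve
$E$. Let $f:X\to X'$ contract $E$. By Lemma \ref{descend}, a component $Z'$ of
$\cU(X')$ is open and dense in $Z$, and it is not a main component. Choose a
rational $H\in A(Z)$ and $P'\in Z'$ such that $f^*P'$ is $H$-semistable. The
class $H'=f_*H$ is ample, and $K_{X'}\cdot H'=(K-E)\cdot H<0$. Pulling back
locally free subsheaves of $\ad P'$ shows that $P'$ is $H'$-semistable. So
$Z'$ is extra, and we conclude by induction.

Suppose now that there is no such curve. By Lemma \ref{restrict},
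\begin{equation}\label{allE}
\Hom(O(-K-E),\ad P)\neq0\quad
\text{for all $P\in Z$ and all $(-1)$-curves $E$.}
\end{equation}
Let $\mathcal{C}$ be the closure of $\{H\in A(Z)\mid K\cdot H=-1\}$ in
$\Pic(X)\otimes\mathbb{R}$.

We claim that $\mathcal{C}\subset A(Z)$. It suffices to show that each
$H\in\mathcal{C}$ is ample. It is nef, and \eqref{allE} gives $H\cdot E\geq1$
for every $(-1)$-curve $E$. Since $\rho\geq3$, every $K$-negative extremal ray
is spanned by a $(-1)$-curve. So $H+K$ is nef by the cone theorem, and
\[
H^2=H\cdot(H+K)+1>0 .
\]
Suppose $H\cdot C=0$ for an irreducible curve $C$. Then $C^2<0$ by the Hodge
index theorem. Also $(K+C)\cdot H=-1$, so $p_a(C)=h^0(O(K+C))=0$. As $X$ is
unnodal, $C$ is a $(-1)$-curve, which contradicts $H\cdot C=0$. The claim now
follows from Nakai's criterion for real classes \cite{CP}.

The set $\mathcal{C}$ is nonempty, closed and convex. It contains no line,
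because it lies in the nef cone. So it has an extreme point $H_0$, and
$H_0\in A(Z)$ by the claim. Define $\Sigma_0$ as in Lemma \ref{cone}(ii). By
that lemma, $\mathcal{C}$ contains $H_0\pm v$ for every small $v$ orthogonal
to $K$ and $\Sigma_0$. Hence $\Sigma_0$ spans $H_0^\perp$. In particular
$H_0$ is rational, and Lemma \ref{tannaka} gives
\[
\rho-1\leq\rk G\leq8 .
\]
So $K^2=10-\rho\geq1$, and $-K$ lies in the interior of the positive cone. The
nef class $H_0+K$ satisfies
\[
(H_0+K)\cdot(-K)=1-K^2\leq0 .
\]
By the Hodge index theorem $H_0=-K$, and then $K^2=1$. Thus $X$ is a del Pezzo
surface of degree one. On such a surface $K^\perp$ is an $E_8$ lattice, and
its roots are the $240$ classes $-K-E$. We conclude by \eqref{allE} and Lemma
\ref{recognize}.
\end{proof}

\subsection{Proof for all rational surfaces}\label{generalsec}

\begin{lemma}\label{family}
$X$ is a fiber of a smooth projective family $\mathcal{X}\to\Delta$, over a
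smooth irreducible variety, whose very general fiber is unnodal. Line bundles
on $\mathcal{X}$ identify the Picard groups of all fibers, preserving $K$ and
the intersection form.
\end{lemma}

\begin{proof}
If $X\neq\PP^2$, it is an iterated blowup of a Hirzebruch surface. The latter
is a fiber of a family of projectivized bundles over $\mathbb{A}^1$ with
general fiber $\mathbb{F}_0$ or $\mathbb{F}_1$. Take the universal iterated
blowup of this family. Its very general fiber is $\mathbb{F}_0$ or a blowup
of $\PP^2$ at very general points. These are unnodal
\cite[Proposition 2.4]{dF}.
\end{proof}

\begin{lemma}\label{unique}
For $H\in\Omega$ rational, $\{K,H\}^\perp$ contains at most one $E_8$
lattice.
\end{lemma}

\begin{proof}
By Lemma \ref{family} and openness of ampleness, we may assume that $X$ is
unnodal. Let $\Lambda$ be such a lattice. Proposition \ref{unnodal}, applied
to $Z_\Lambda$, shows that $\Lambda=f^*(K_Y^\perp)$ for some $f:X\to Y$. Put
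$\kappa=-f^*K_Y$, and let $e_i$ be the total exceptional classes of $f$. Then
\[
\Pic(X)=\Lambda\oplus\mathbb{Z}\kappa\oplus\bigoplus\mathbb{Z}e_i,\qquad
K=-\kappa+\sum e_i,\qquad H=a\kappa-\sum m_ie_i ,
\]
where $m_i>0$ and $a>\sum m_i$. Let $\beta=v+b\kappa-\sum c_ie_i$, with
$v\in\Lambda$, be a class of square $-2$ in $\{K,H\}^\perp$. Then
\[
b=\sum c_i,\qquad ab=\sum m_ic_i,\qquad \sum c_i^2=b^2+2+v^2\leq b^2+2 .
\]
If $b\neq0$, the second equation gives $\max|c_i|\geq|b|+1$, which contradicts
the third. So $b=0$, and either $\beta\in\Lambda$ or $\beta=e_i-e_j$. Hence
every other irreducible factor of the root system of $\{K,H\}^\perp$ is of
type $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exceptional}]
Take $H_0,H_1$ as in \eqref{near}, and an $H_0$-semistable $P\in Z$ which
satisfies Proposition \ref{wall}. Take the family of Lemma \ref{family},
shrunk so that $H_0$ and $H_1$ are ample on all fibers. We regard $P$ as a
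point of the stack of $G$-bundles on the fibers of $\mathcal{X}\to\Delta$.

The reduction of $P$ to $Q$ is a section of $P/Q\to X$ with normal bundle $N$.
Since $H^1(N)=0$, this section deforms along with any deformation of the pair
$(X,P)$. The class $c_1(\fq)$ stays constant, and it has positive
$H_1$-degree. So $P$ has an open neighborhood $\cV$ all of whose members are
$H_0$-semistable and $H_1$-unstable. The morphism $\cV\to\Delta$ is smooth,
because $H^2$ of the adjoint bundles vanishes. In particular it is open.

Suppose $X_t$ is unnodal and $\cV_t$ is nonempty. For any component of
$\cU(X_t)$ which meets the open substack $\cV_t$, the semistable cone contains
$H_0$ but not $H_1$. So this component is extra. By Proposition
\ref{unnodal}, $G=E_8$ and the component is $Z_\Lambda$ for some
$\Lambda\subset\{K,H_0\}^\perp$. By Lemma \ref{unique}, $\Lambda$ does not
depend on $t$ or on the component. By Lemma \ref{recognize}, the only member
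of $\cV_t$ is the bundle $P_\Lambda$ over $X_t$.

These points are dense in $\cV$, since $\cV\to\Delta$ is open. By
semicontinuity, $\Hom(O(\alpha),\ad P)\neq0$ for every root
$\alpha\in\Lambda$. Lemma \ref{recognize} now gives $P\cong P_\Lambda$, so
$Z=Z_\Lambda$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{stable}}\label{proofs}

We return to arbitrary $X$ and $G$.

\begin{proof}[Proof of Theorem \ref{main}]
The connected components of $\cM_H(k)$ are its nonempty intersections with
the components of $\cU(X)$, and they are irreducible. The main component
$Z_k$ always meets $\cM_H(k)$. If $X$ is irrational, no other component does,
by Proposition \ref{irrational}. If $X$ is rational, any other one is extra.
By Proposition \ref{classical} and Theorem \ref{exceptional}, it is some
$Z_\Lambda$, so $G=E_8$ and $k=4$. The component $Z_\Lambda$ meets $\cM_H(4)$
if and only if $H\in\Lambda^\perp$. There is at most one such $\Lambda$ by
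Lemma \ref{unique}, and the intersection consists of $P_\Lambda$ by Lemma
\ref{recognize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
The bundle $P_\Lambda$ reduces to a torus, so it is not stable. Hence the
$H$-stable bundles form an open substack of $Z_k$. It is nonempty exactly
when a very general $P\in Z_k$ is $H$-stable. For such a bundle
$\Sigma(P)\subset\Sigma(P_R)$. By \eqref{antieff}, the class of a subsheaf of
$\ad P$ has negative degree for one polarization if and only if it has
negative degree for all of them. So the stability of $P$ does not depend on
$H$. Finally, any two nonempty open substacks of $Z_k$ are birational.
\end{proof}

\begin{remark}
Further exceptions occur for groups which are not simply connected, and we do
not classify them. Let $X$ be a del Pezzo surface of degree one, with $H=-K$.
Write
\[
K^\perp=\{(x,y)\in D_4^*\oplus D_4^*\mid x-y\in D_4\}.
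\]
The two inclusions $\varphi_1,\varphi_2:D_4\to K^\perp$ define two
non-isomorphic, rigid and semistable $PSO_8$-bundles, both with
$c_2(\ad)=24$. They have the same class in $H^2(X,\pi_1(PSO_8))$, because
$\varphi_1-\varphi_2$ extends to the weight lattice $D_4^*$. So they give two
components with the same topological invariants.
\end{remark}

\section{Appendix}

We first recall the classification of $G$-bundles over $\PP^1$ \cite{R}. Each
of them is induced from $O(1)$ by a unique dominant element $\lambda$ of the
coroot lattice, its splitting type. The bundles of type $\lambda$ form a
smooth locally closed substack of $\Bun_G(\PP^1)$, of codimension
\[
h^1(\ad)=\sum_{\alpha>0}\max(\langle\alpha,\lambda\rangle-1,0).
\]

\begin{lemma}\label{line}
(i) $h^1(\ad)=0$ if and only if $\lambda=0$. So the trivial bundle is open
and dense.

(ii) $h^1(\ad)=1$ if and only if $\lambda=\theta^\vee$.

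(iii) Up to isomorphism, there is exactly one $G$-bundle $\mathcal{P}_0$ over
$\PP^1_{\CC[[t]]}$ whose special fiber has type $\theta^\vee$ and whose
Kodaira--Spencer class is nonzero.
\end{lemma}

\begin{proof}
The only element of the coroot lattice which pairs to $0$ or $\pm1$ with every
root is zero. This gives (i). The equality $h^1(\ad)=1$ means that
$\langle\theta,\lambda\rangle=2$ and
$\langle\alpha,\lambda\rangle\in\{0,1\}$ for all other positive roots. This
holds for $\theta^\vee$. If it holds for $\lambda$, then
$\lambda-\theta^\vee$ pairs to $0$ or $\pm1$ with every root. This gives
(ii).

For (iii), let $V_t$ be the extension of $O(1)$ by $O(-1)$ with class
$t\in H^1(O(-2))$. Through the $SL_2$ attached to $\theta$, it induces a
versal deformation of the bundle of type $\theta^\vee$. By versality and
Grothendieck's existence theorem, any bundle as in (iii) is induced from
$V_{ut}$ for a unit $u\in\CC[[t]]$. Since $u$ has a square root,
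$V_{ut}\cong V_t$ as $SL_2$-bundles.
\end{proof}

Next let $H$ be a rational ample class. Tensor products of semistable bundles
are semistable, and so are all vector bundles associated with a semistable
$G$-bundle \cite{RR,HL}. If $P$ is unstable, then the part with slopes
$\geq0$ of the Harder--Narasimhan filtration of $\ad P$ is, away from a finite
set, the adjoint bundle of a reduction to a proper parabolic subgroup
\cite{AAB}. The bundle $P$ is stable if the adjoint bundle of every reduction
to a proper parabolic subgroup, defined away from a finite set, has negative
degree. Semistability and stability are open conditions \cite{HL,GS}.

The group in the last lemma is a version of the holonomy group of Balaji and
Koll\'ar \cite{BK}.

\begin{lemma}\label{tannaka}
Let $P$ be $H$-semistable. Inside the category of $H$-semistable vector
bundles of degree zero, $\ad P$ generates a tensor category equivalent to the
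representations of an algebraic subgroup $\Gamma\subset\Aut(\fg)$, with
$\ad P$ corresponding to $\fg$. The character group $X^*(\Gamma)$ embeds in
$\Pic(X)$. The classes $\xi\in\Sigma(P)$ with $\xi\cdot H=0$ span a space of
dimension at most $\rk G$.
\end{lemma}

\begin{proof}
A morphism of semistable bundles of degree zero has constant rank away from a
finite set. So these bundles form a rigid abelian tensor category, in which
cokernels are the double duals of the usual ones. The generic fiber is a
fiber functor over $\CC(X)$. The subcategory generated by $\ad P$ is thus
Tannakian and has a tensor generator, so it is neutral over $\CC$ \cite{D}.
Its group $\Gamma$ acts faithfully on the fiber of $\ad P$, which is a Lie
algebra isomorphic to $\fg$, and it preserves the bracket.

The characters of $\Gamma$ are the isomorphism classes of line bundles in this
subcategory. They include the determinants of all subsheaves of $\ad P$ of
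degree zero. The rank of $X^*(\Gamma)$ is at most the dimension of a maximal
torus of $\Gamma$, hence at most $\rk G$.
\end{proof}

\end{document}
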